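\documentclass{amsart}
\usepackage{amssymb, amsthm, amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{disc}[thm]{Discussion}

\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}\ }
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Projective splinters are rationally chain connected]
{Projective splinters of characteristic $p$ are rationally chain connected}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

A Noetherian scheme $X$ is a {\it splinter}\/ if the map $\cO_X\to\pi_*\cO_Y$ has
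an $\cO_X$--linear retraction for every finite surjective morphism $\pi:Y\to X$.
Varieties of characteristic $p>0$ with this property are also called {\it globally
$+$--regular}, see \cite{BMP}. Globally F--regular varieties are splinters, and
splinters are normal and F--split. Jovinelly, Lehmann and Riedl recently proved
that projective globally F--regular varieties are rationally chain connected
\cite{JLR2}, following work on threefolds in \cite{GLPSTZ}. The corresponding
question for projective splinters is raised in \cite{OPTWX} and in \cite{LL}. We
answer it in every dimension and every positive characteristic.

By a {\it cover}\/ we mean a finite surjective morphism $\pi:Y\to X$ of normal
varieties. It is {\it crepant}\/ if $K_{Y/X}=K_Y-\pi^*K_X$ is linearly equivalent
to zero.

\begin{thm}\label{main}
Let $X$ be a projective variety over an algebraically closed field of
characteristic $p>0$, and suppose that $X$ is a splinter. Then:
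\begin{enumerate}
\item Every proper variety birational to $X$, and in particular $X$ itself, is
rationally chain connected.
\item The \'etale fundamental group of the smooth locus $X_{\reg}$ is finite, of
order prime to $p$.
\item There is a crepant cover of $X$ which factors through every crepant cover of
$X$.
\end{enumerate}
\end{thm}

Krah and Vial showed that a proper splinter of positive dimension has negative
Kodaira dimension and trivial Nori fundamental group scheme \cite{KV}. Rational
chain connectedness was obtained in \cite{OPTWX} for $\mathbb Q$--Cartier pairs of
dimension at most three when $p\ge 11$, also in flat families. Li and Liu obtained
it when $-K_X$ is $\mathbb Q$--Cartier and semiample, by showing that $X$ is then
globally F--regular \cite[Theorem 1.4]{LL}. The version of Theorem \ref{main}(1)
for families is Corollary \ref{family}. For globally F--regular varieties, part (2)
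is due to Carvajal-Rojas, Schwede and Tucker \cite{CST}; the case of quasi-torsors
in part (3) is treated in \cite{Vi}, and that of purely inseparable covers in
\cite{JLR2}.

All three parts are deduced from the following statement, in which slopes are taken
with respect to the pullback of an ample divisor on $X$.

\begin{thm}\label{negative}
A projective splinter $X$ of positive dimension over an algebraically closed field
of characteristic $p$ has a purely inseparable crepant cover $Y\to X$ with
$\mu_{\max}(\Omega_Y)<0$.
\end{thm}

We use the crepant covers of \cite{JLR2}, obtained from the slope zero part of the
cotangent sheaf. The issue is to show that a tower of such covers stops. In the
globally F--regular case this comes from the positivity of the F--signature, which
the definition of a splinter does not provide. We show instead that an infinite
tower is induced by a rational fibration whose base carries a distinguished form of
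top degree, and that the splinter property descends to this base in codimension
one. The form is then the trace of a regular form from every finite cover of a
suitable projective multisection, which is impossible.

The fibration is found by an order of vanishing estimate of the kind used by Bost
\cite{Bo} and Bogomolov--McQuillan \cite{BM}. For towers of purely inseparable
subfields in general, see \cite{Ek, Gr}. The final contradiction rests on the
theorem of Hochster and Huneke on killing cohomology by finite covers \cite{HH}.
The device of trivializing a torsion canonical class on a cyclic cover, and then
killing a Frobenius stable class in a finite extension, occurs in Singh's proof
that $\mathbb Q$--Gorenstein splinter rings are F--regular \cite{Si}. The passage
from Theorem \ref{negative} to parts (1) and (2) of Theorem \ref{main} follows
\cite{JLR1, JLR2}.

\section{Preliminaries}

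Throughout, $k$ is an algebraically closed field of characteristic $p>0$, $F$ is the
absolute Frobenius morphism, and $q=p^e$. An open set is {\it big}\/ if its
complement has codimension at least two. Pullbacks, exact sequences and isomorphisms
of torsion-free sheaves on normal varieties are understood on a big open set. We fix
an ample divisor $H$ on a normal projective variety $X$, and polarize covers of $X$
by the pullback of $H$. A separable cover is crepant precisely when it is
{\it quasi-\'etale}, that is, \'etale in codimension one. A {\it divisorial ring}\/
of $X$ is the local ring of $X$ at the generic point of a prime divisor.

\begin{thm}[Jovinelly--Lehmann--Riedl]\label{JLR}
Let $X$ be a normal projective F--split variety of positive dimension.
\begin{enumerate}
\item The Frobenius pullbacks of a semistable sheaf on $X$ are semistable.
\item Every torsion-free quotient of the tangent sheaf $\cT_X$ has pseudoeffective
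first Chern class. In particular $\mu_{\max}(\Omega_X)\le0$.
\item If $\mu_{\max}(\Omega_X)<0$, there are a smooth projective curve $C$ and a
morphism $u:C\to X_{\reg}$ such that $u^*\cT_X$ is ample.
\end{enumerate}
\end{thm}

\begin{proof}
Parts (1) and (2) are \cite[Corollary 3.4 and Theorem 1.8]{JLR2}. Under the
hypothesis of (3), the first Chern class of each nonzero torsion-free quotient of
$\cT_X$ is pseudoeffective and not numerically trivial. This is the positive
quotient property, so \cite[Theorem 1.7]{JLR1} applies; see also
\cite[\S1.4]{JLR2}.
\end{proof}

By (1), a semistable sheaf on an F--split variety stays semistable on every cover.
Tensor products of such sheaves are semistable as well, see \cite[Theorem 3.23]{RR}
and \cite[Theorem 6.1]{La}. Hence so are symmetric powers, being quotients of tensor
powers of the same slope. Using the Harder--Narasimhan filtration, we get
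\begin{equation}\label{sym}
\mu_{\max}(\Sym^jG)\le j\,\mu_{\max}(G)
\end{equation}
for every nonzero torsion-free sheaf $G$.

The lifting argument in the next lemma is standard, compare \cite{KV}.

\begin{lem}\label{crepant}
Let $X$ be a projective splinter, $\pi:Y\to X$ a cover, and $\cA=\pi_*\cO_Y$. Then
$\mu_{\max}(\cA)\le0$, and
$$
\pi\text{ is crepant}\iff \deg K_{Y/X}=0\iff\deg\cA=0 .
$$
If $\pi$ is crepant, then $Y$ is a splinter.
\end{lem}

\begin{proof}
The maximal destabilizing subsheaf of $\cA$ pulls back to a semistable sheaf with a
nonzero map to $\cO_Y$, so its slope is at most zero. Duality gives
$\cA^\vee=\pi_*\cO_Y(K_{Y/X})$. Thus a retraction $\tau:\cA\to\cO_X$ is a nonzero
section of $K_{Y/X}$, and $-2c_1(\cA)=\pi_*K_{Y/X}$. The equivalences follow.

If $\pi$ is crepant, $\tau$ generates $\cA^\vee$ as an $\cA$--module. Let $Y'\to Y$
be finite and surjective. By adjunction, a retraction $\cO_{Y'}\to\cO_X$ has the
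form $\tau\circ\psi$ with $\psi:\cO_{Y'}\to\cO_Y$ linear over $\cO_Y$. Then
$\psi(1)$ is a nonzero element of the field $H^0(Y,\cO_Y)$, so a multiple of $\psi$
is a retraction.
\end{proof}

\begin{lem}\label{linear}
Let $M_1\supseteq M_2\supseteq\cdots$ be subfields of a field $L$, with intersection
$K$. If $v_1,\dots,v_d\in L$ are linearly independent over $K$, they are linearly
independent over $M_i$ for $i\gg0$.
\end{lem}

\begin{proof}
The subspaces of $L^d$ spanned by the $M_i$--linear relations decrease, so they
stabilize. The reduced echelon basis of the limit has entries in every $M_i$, and
therefore consists of relations over $K$. Hence the limit is zero.
\end{proof}

For a finitely generated field $K$ over $k$, let $\omega_K$ be the top exterior power
of $\Omega_K$. For a finite extension $K'$ there is the trace
$\Tr_{K'/K}:\omega_{K'}\to\omega_K$ of duality theory, which is transitive in towers
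and identifies $\omega_{K'}$ with $\mathrm{Hom}_K(K',\omega_K)$. If $R$ is a
divisorial ring of a model of $K$, and $R'$ is its integral closure in $K'$, then
\begin{equation}\label{dual}
\omega_{R'}=\{\eta\in\omega_{K'}:\Tr_{K'/K}(R'\eta)\subseteq\omega_R\}.
\end{equation}

\begin{lem}\label{kill}
Let $W$ be a normal projective variety of dimension $r>0$. There is a cover
$W'\to W$ for which the trace $H^0(W',\omega_{W'})\to H^0(W,\omega_W)$ is zero.
\end{lem}

\begin{proof}
The trace is dual to $H^r(W,\cO_W)\to H^r(W',\cO_{W'})$. This map is zero for a
suitable cover by \cite[Theorem 1.2]{HH}; see also \cite[Theorem 1.5]{Bh}.
\end{proof}

\begin{lem}\label{multisection}
Let $X$ be a normal projective variety, and $k\subset K\subseteq k(X)$ a subfield of
transcendence degree $r>0$. Let $\mathcal V$ be the set of rings $A\cap K$ other than
$K$, where $A$ runs over the divisorial rings of $X$. Then the members of
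$\mathcal V$ are divisorial rings of a normal model of $K$. Moreover there is a normal
projective variety $W$, with $k(W)$ a finite extension of $K$, such that every
divisorial ring of $W$ contracts to a member of $\mathcal V$.
\end{lem}

\begin{proof}
Flatten the graph of the rational map from $X$ to a projective model of $K$
\cite{RG}, and normalize the base. This gives a normal projective model $Z$ of $K$,
a big open set $U\subseteq X$, and a flat morphism $f:U\to Z$. By flatness,
$\mathcal V$ is the set of divisorial rings of the open set $f(U)$.

Let $s=\dim X-r$, and assume that $H$ is very ample. Let $W_0$ be the zero locus of
general sections $g_1,\dots,g_s$ of $2H$. It is a variety of dimension $r$, and
$W_0\cap U$ is big in $W_0$. We claim that $f|_{W_0\cap U}$ is quasi-finite on a big
open set. Fix $x\in U$, and consider the tuples $(g_1,\dots,g_s)$ vanishing at $x$.
Suppose their zero locus meets the $s$--dimensional fibre $f^{-1}(f(x))$ in positive
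dimension at $x$. Then some $g_j$ vanishes on a positive dimensional component
through $x$ of $f^{-1}(f(x))\cap V(g_1,\dots,g_{j-1})$. This imposes at least three
conditions on a section of $2H$, so at least two beyond vanishing at $x$. The claim
follows by counting dimensions in the incidence variety of pairs $(x,(g_j))$.

Thus $W_0$ is generically finite over $Z$, and its points of codimension one map to
points of codimension one in $f(U)$. Take $W$ to be the normalization of $W_0$.
\end{proof}

\begin{lem}\label{epp}
Let $R\subseteq A$ be an extension of discrete valuation rings, both essentially of
finite type over $k$, whose fraction fields form a regular extension $K\subseteq L$.
There is a finite separable extension $K'$ of $K$ such that the integral closure of
$A$ in $L\otimes_KK'$ is essentially smooth over the integral closure of $R$ in $K'$.
\end{lem}

\begin{proof}
This is a form of Epp's theorem \cite{Ep}, see \cite[Tag 0BRP]{St}.
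\end{proof}

\begin{disc}\label{tower}
We recall a construction from \cite{JLR2}. Let $X$ be a projective splinter of
dimension $n>0$, with function field $L$. Let $N\subseteq\Omega_X$ be the maximal
destabilizing subsheaf if $\mu_{\max}(\Omega_X)=0$, and let $N=0$ otherwise. Put
$G=\Omega_X/N$, and let $r$ and $s=n-r$ be the ranks of $N$ and $G$. By Theorem
\ref{JLR}(2), all Harder--Narasimhan slopes of $G$ are negative.

The subsheaf $G^\vee\subseteq\cT_X$ is closed under brackets and $p$th powers.
Indeed, the obstructions are maps from $G^\vee\otimes G^\vee$ and $F^*G^\vee$, whose
slopes are positive, to $N^\vee$, which is semistable of degree zero. Let
$\pi:X_1\to X$ be the normalization in
$$
L_1=\{g\in L^{1/p}: d(g^p)\in N\otimes L\}.
$$
We use the local structure of $p$--closed foliations \cite[\S\S2--3]{Ek}. Each
divisorial ring $A$ of $X$ has a $p$--basis $x_1,\dots,x_r,y_1,\dots,y_s$ over $A^p$
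such that $N$ is generated by the $dx_i$, and such that the integral closure of $A$
in $L_1$ is $A_1=A[x_1^{1/p},\dots,x_r^{1/p}]$. In particular $\deg\pi=p^r$, and $N$
is generated at $A$ by $d(A_1^p)$. With $Q=\Omega_{X_1/X}$, we have
$$
0\to\pi^*G\to\Omega_{X_1}\to Q\to0,\qquad F^*Q\cong\pi^*N .
$$
Hence $Q$ is semistable of degree zero, and $K_{X_1/X}=c_1(Q)-\pi^*c_1(N)$ has degree
zero. By Lemma \ref{crepant}, $\pi$ is crepant and $X_1$ is a splinter.

Let $N_1\subseteq\Omega_{X_1}$ be defined like $N$. The kernel of $N_1\to Q$ has
nonnegative degree and lies in $\pi^*G$, so it is zero. Thus the rank of $N_1$ is at
most $r$. If it equals $r$, comparing degrees shows that $N_1\to Q$ is an
isomorphism. In this case $\det N_1\cong\pi^*\det N$ by crepancy, and
$(\det N_1)^{p}\cong\pi^*\det N$ by the formula for $F^*Q$. Therefore
\begin{equation}\label{det}
\det N_1\cong\pi^*\det N,\qquad(\det N_1)^{p-1}\cong\cO_{X_1}.
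\end{equation}
Finally, the formation of $N$ and of $X_1$ commutes with quasi-\'etale base change,
since the Harder--Narasimhan filtration of $\Omega_X$ does.
\end{disc}

\section{The main result}

\begin{proof}[Proof of Theorem \ref{negative}]
Iterate Discussion \ref{tower} to get crepant covers $\cdots\to X_2\to X_1\to X_0=X$
with subsheaves $N_i\subseteq\Omega_{X_i}$ of nonincreasing rank. We must show that
$N_i=0$ for some $i$. Suppose this is not so.

After replacing $X$ by some $X_i$, all the $N_i$ have the same rank $r>0$, and
$(\det N_0)^{p-1}$ is trivial by \eqref{det}. The cyclic cover defined by $\det N_0$
is quasi-\'etale, so it is again a splinter, and its tower is obtained by base
change. Passing to this cover, we may assume that $\det N_0$ is trivial. By
\eqref{det}, every $\det N_i$ is then trivial. We write $N=N_0$, $G=\Omega_X/N$ and
$s=n-r$, and replace $H$ by a very ample multiple.

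Let $L_i=k(X_i)$, $L=L_0$, and
$$
M_i=L_i^{p^i},\qquad K=\bigcap_iM_i .
$$
Since $L_{i+1}^p\subseteq L_i\subseteq L_{i+1}$, the $M_i$ are decreasing subfields of
$L$, with $M_i^p\subseteq M_{i+1}$ and $[L:M_i]=p^{is}$.

\step{Step 1. Taylor expansions.}
Let $A$ be a divisorial ring of $X$, let $A_i$ be its integral closure in $L_i$, and
put $B_i=A_i^{p^i}=A\cap M_i$. At $A_{i+1}$, the sheaf $N_{i+1}$ is generated by
$d(A_{i+2}^p)$, and it maps onto $\Omega_{A_{i+1}/A_i}$. A finite purely inseparable
extension of local rings is generated by any set of elements whose differentials
generate the module of relative differentials. Hence $A_{i+1}=A_i[A_{i+2}^p]$.
Taking $p^{i+1}$th powers gives $B_{i+1}=B_i^p[B_{i+2}]$, and so
$A^p[B_{i+1}]=A^p[B_{i+2}]$. It follows that
\begin{equation}\label{generate}
A^p[B_i]=B_1\qquad\text{for all }i\ge1 .
\end{equation}
Choose $y_1,\dots,y_s\in A$ as in Discussion \ref{tower}. By \eqref{generate}, the
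module $\Omega_{A/B_e}=\Omega_{A/B_1}$ is the stalk of $G$, and is free on the $dy_j$.
Thus $A=B_e[y_1,\dots,y_s]$. Since $y_j^q\in B_e$ and $[L:M_e]=q^s$, we get
\begin{equation}\label{basis}
A=\bigoplus_{0\le\alpha_j<q}B_e\,y^\alpha,\qquad
A\otimes_{B_e}A=A[T_1,\dots,T_s]/(T_1^q,\dots,T_s^q),
\end{equation}
where $T_j=1\otimes y_j-y_j\otimes1$. Therefore
$\varprojlim_eL\otimes_{M_e}L=L[[T]]$, and $g\mapsto1\otimes g$ defines a $K$--algebra
homomorphism
$$
h:L\to L[[T]],\qquad h(g)=\sum_\alpha D_\alpha(g)\,T^\alpha,\qquad
h(A)\subseteq A[[T]].
$$
Here $h(y_j)=y_j+T_j$, and the $D_\alpha$ with all $\alpha_j<q$ form an $A$--basis of
$\End_{B_e}(A)$. The limit ring, its maximal ideal $I$ and the map $h$ do not depend
on $A$ or on $y$, and $I^j/I^{j+1}=\Sym^j(G\otimes L)$.

\step{Step 2. The extension $L/K$ is regular of transcendence degree $s$, and
$M_e=KL^q$.}
If $s=0$ then $K=L$, so assume $s>0$. By \eqref{generate} we have $L^pM_{i+1}=M_1$,
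and so
$$
[L^pM_{i+1}:M_{i+1}]=p^{is}=[L^p:M_i^p].
$$
Thus $L^p$ and $M_{i+1}$ are linearly disjoint over $M_i^p$. By Lemma \ref{linear},
finitely many elements of $K$ which are linearly independent over $K^p$ remain so over
$M_i^p$ for large $i$, and hence over $L^p$. This shows that $L/K$ is separable. If
$g\in L$ is algebraic over $K$, then $g\in K(g^q)\subseteq M_e$ for all $e$, so
$g\in K$. Therefore $L/K$ is regular.

Let $t$ be its transcendence degree. As $KL^q\subseteq M_e$ and $[L:KL^q]=q^t$, it
remains only to prove that $t\le s$. Regard $V=H^0(X,\cO_X(mH))$ as a subspace of $L$,
and let $d(m)$ be the dimension of its $K$--span. If $H$ is taken effective, $V$
contains the polynomials of degree at most $m$ in a fixed set of generators of $L$.
Hence $d(m)\ge\binom{m+t}{t}$.

Consider the $L$--linear map $V\otimes_kL\to L[[T]]$ extending $h$. By Lemma
\ref{linear}, the $M_e$--span of $V$ has dimension $d(m)$ for $e\gg0$, so this map has
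rank $d(m)$. Let $\cE^j\subseteq V\otimes\cO_X$ be the saturated subsheaf whose
generic fibre is the preimage of $I^j$. Taking leading terms gives injections
$$
\cE^j/\cE^{j+1}\hookrightarrow\Sym^jG\otimes\cO_X(mH).
$$
To see that these are regular at a divisorial ring $A$, let $\ell\in L$ be a local
generator of $\cO_X(mH)$. Then $h(v)=h(\ell)h(v/\ell)$ for $v\in V$, where $h(\ell)$
has constant term $\ell$ and $h(v/\ell)\in A[[T]]$.

Let $d_j$ be the rank of $\cE^j/\cE^{j+1}$, so that $\sum d_j=d(m)$ and
$d_j\le\binom{j+s-1}{s-1}$. Put $\delta=-\mu_{\max}(G)>0$. A quotient of a trivial
bundle has nonnegative degree. Applying this to $(V\otimes\cO_X)/\cE^J$ for $J\gg0$,
and using \eqref{sym}, we obtain
$$
0\le\sum_jd_j\,(mH^n-j\delta).
$$
Hence the indices $j\le2mH^n/\delta$ account for at least half of $\sum d_j$, and
$$
d(m)\le2\binom{\lfloor2mH^n/\delta\rfloor+s}{s}.
$$
Letting $m$ grow shows that $t\le s$.

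\step{Step 3. A form on the base.}
The field $K$ has transcendence degree $r$ over $k$. Since $M_1=KL^p$, we have
$N\otimes L=\Omega_K\otimes_KL$. Fix a nonzero $\eta\in\omega_K$, and write a global
generator of $\det N$ as $\sigma=g\eta$ with $g\in L$. We claim that $g\in K$.

Transport a global generator of $\det N_e$ along the $q$th power isomorphism
$L_e\to M_e$. Under this isomorphism, the stalk of $N_e$ at $A_e$ becomes the submodule
of $\Omega_{B_e}$ generated by $d(B_{e+1})$. As $M_{e+1}=KM_e^p$, the transported form
is $g_e\eta$ for some $g_e\in M_e$. By \eqref{generate}, the image of $d(B_{e+1})$ in
$\Omega_A$ generates $N$ at $A$. Thus $g_e\eta$ generates $\det N$ at every $A$, and
$g/g_e$ is constant. Hence $g\in M_e$ for all $e$, as claimed.

We have found $\sigma\in\omega_K$ such that, for each divisorial ring $A$ and with
$dy=dy_1\wedge\dots\wedge dy_s$,
\begin{equation}\label{sigma}
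\omega_A=A\cdot\sigma\wedge dy .
\end{equation}

\step{Step 4. A relative Frobenius splitting.}
Let $K'$ be a finite extension of $K$. Then $L'=L\otimes_KK'$ is a field. For a
divisorial ring $A$ of $X$, put $R=A\cap K$, and let $A'$ and $R'$ be the integral
closures of $A$ in $L'$ and of $R$ in $K'$. Extend $h$ and the $D_\alpha$ to $L'$,
linearly over $K'$. We have
\begin{equation}\label{seidenberg}
D_\alpha(A')\subseteq A'\qquad\text{for all }\alpha ,
\end{equation}
by an argument of Seidenberg \cite{Se}. Indeed, $h(A[R'])\subseteq A'[[T]]$, and
$A[R']$ has fraction field $L'$. So for $b\in A'$, the series $h(b)$ lies in the
fraction field of $A'[[T]]$. It is integral over this ring, which is normal.

Write $b\in A'$ as $\sum b_\alpha y^\alpha$, with $0\le\alpha_j<q$ and
$b_\alpha\in M_eK'$. Applying the operators $D_\alpha$, by descending induction on
$|\alpha|$, we see that $b_\alpha\in A'$. Thus
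\begin{equation}\label{basis2}
A'=\bigoplus_{0\le\alpha_j<q}(A'\cap M_eK')\,y^\alpha .
\end{equation}

Since $X_1$ is a splinter, $\cO_{X_1}\subseteq\cO_X^{1/p}$ splits. Taking $p$th powers
gives an $M_1$--linear map $\kappa:L\to M_1$ with $\kappa(1)=1$ and
$\kappa(A)\subseteq A$ for every $A$. Let $\overline K$ be an algebraic closure of
$K$, let $\overline L=L\otimes_K\overline K$, and let $\overline A$ be the integral
closure of $A$ in $\overline L$. As $M_1\otimes_K\overline K=\overline L^{\,p}$, we
may define
$$
\varphi:\overline L\to\overline L,\qquad
\varphi(b)=\big((\kappa\otimes1)(b)\big)^{1/p}.
$$
This map is additive, with $\varphi(a^pb)=a\varphi(b)$ and $\varphi(1)=1$. Since
$\kappa$ is an $A$--linear combination of the $D_\alpha$, \eqref{seidenberg} shows that
$\varphi(\overline A)\subseteq\overline A$. Also
$\varphi(LK^{1/p^i})\subseteq LK^{1/p^{i+1}}$. Consequently
$$
\kappa_e(b)=\varphi^e(b)^q
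$$
defines an $M_e$--linear map $L\to M_e$ with $\kappa_e(1)=1$ and
$\kappa_e(A)\subseteq A$ for every $A$.

Call $A$ {\it horizontal}\/ if $K\subseteq A$. We claim:
\begin{equation}\label{constant}
\text{if $b\in L$ lies in every horizontal $A$, then $\kappa_e(b)\in K$ for $e\gg0$.}
\end{equation}
Let $S$ be a normal projective model of $\overline L$ over $\overline K$. Choose an
effective Cartier divisor $D$ on $S$ with $\varphi(\cO_S)\subseteq\cO_S(D)$ and
$b\in H^0(S,\cO_S(D))$. Then
$$
\varphi(\cO_S(2D))\subseteq\varphi(\cO_S(pD))\subseteq\cO_S(2D).
$$
Let $E$ be the intersection of $H^0(S,\cO_S(2D))$ with all the rings $\overline A$ for
$A$ horizontal. This is a finite dimensional $\overline K$--vector space which contains
$b$ and is stable under the $p^{-1}$--linear map $\varphi$. Hence for $e\gg0$, the
space $\varphi^e(E)$ is spanned by vectors fixed by $\varphi$.

Let $v\in E$ be such a vector, and let $A$ be a divisorial ring which is not
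horizontal. The maximal ideal of $A$ contains a nonzero element of $K$, so there is a
nonzero $z\in A\cap K$ with $zv\in\overline A$. For every $i$ we have
$z^{1/p^i}v=\varphi^i(zv)\in\overline A$, and so $zv^{p^i}\in\overline A$. Taking
valuations in $L(v)$ gives $v\in\overline A$. Thus $v$ is integral over all divisorial
rings of $X$. It is therefore a regular function on a cover of $X$, so $v\in k$. We
conclude that $\varphi^e(b)\in\overline K$, and $\kappa_e(b)\in L\cap\overline K=K$.
This proves \eqref{constant}.

\step{Step 5. Descent of the splinter property.}
We show that for each finite extension $K'$ of $K$ there is a $K$--linear map
$\lambda:K'\to K$ such that
\begin{equation}\label{lambda}
\lambda(1)=1,\qquad(1\otimes\lambda)(A')\subseteq A
\quad\text{for every divisorial ring $A$ of $X$.}
\end{equation}
As $X$ is a splinter, there is an $L$--linear map $\psi:L'\to L$ with $\psi(1)=1$ and
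$\psi(A')\subseteq A$ for all $A$. If $A$ is horizontal, then $K'\subseteq A'$ and so
$\psi(K')\subseteq A$. Applying \eqref{constant} to the images of a $K$--basis of $K'$,
we find $e$ with $\kappa_e\psi(K')\subseteq K$. Let $\lambda=\kappa_e\psi|_{K'}$.

The maps $1\otimes\lambda$ and $\kappa_e\psi$ are both $M_e$--linear, so they agree on
$M_eK'$. Hence $1\otimes\lambda$ sends $A'\cap M_eK'$ into $A$. It is $L$--linear, so
\eqref{lambda} follows from \eqref{basis2}.

Given such a map $\lambda$, define $\sigma'\in\omega_{K'}$ by
\begin{equation}\label{sigmaprime}
\Tr_{K'/K}(a\sigma')=\lambda(a)\sigma\qquad\text{for all }a\in K'.
\end{equation}
In particular $\Tr_{K'/K}(\sigma')=\sigma$.

\step{Step 6. The form $\sigma$ has no poles on $\mathcal V$.}
Let $\mathcal V$ be as in Lemma \ref{multisection}, and let $R=A\cap K\in\mathcal V$.
We show that $\sigma\in\omega_R$. This does not follow from \eqref{sigma} alone,
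because $A$ may be wildly ramified over $R$.

By Lemma \ref{epp}, choose $K'$ finite separable over $K$ with $A'$ essentially smooth
over $R'$. Then $\Omega_{A'/R'}$ is free of rank $s$. By \eqref{seidenberg}, the
$K'$--linear derivations $\partial/\partial y_j$ preserve $A'$, so the $dy_j$ are a
basis of this module. Therefore
\begin{equation}\label{smooth}
\omega_{A'}=A'\cdot\omega_{R'}\wedge dy .
\end{equation}
Take $\lambda$ and $\sigma'$ as in Step 5. For $b\in A'$ we have
$$
\Tr_{L'/L}(b\,\sigma'\wedge dy)=(1\otimes\lambda)(b)\,\sigma\wedge dy\in\omega_A
$$
by \eqref{sigma} and \eqref{lambda}. So $\sigma'\wedge dy\in\omega_{A'}$ by
\eqref{dual}. Now $A'\cap K'=R'$, since an element of $K'$ has the same minimal
polynomial over $K$ and over $L$. Thus \eqref{smooth} gives $\sigma'\in\omega_{R'}$,
and $\sigma=\Tr_{K'/K}(\sigma')\in\omega_R$.

\step{Step 7. The contradiction.}
Let $W$ be given by Lemma \ref{multisection}. Since $r>0$, we may choose $W'\to W$ as
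in Lemma \ref{kill}. Apply Step 5 to $K'=k(W')$, obtaining $\lambda$ and $\sigma'$. For
$R=A\cap K\in\mathcal V$, we have $\lambda(R')\subseteq A\cap K=R$ by \eqref{lambda},
and $\sigma\in\omega_R$ by Step 6. Hence $\sigma'\in\omega_{R'}$ by \eqref{sigmaprime}
and \eqref{dual}.

Every divisorial ring of $W'$ is a localization of $R'$ for some $R\in\mathcal V$.
Therefore $\sigma'\in H^0(W',\omega_{W'})$, and its trace to $W$ is zero. But then
$$
\sigma=\Tr_{K'/K}(\sigma')=\Tr_{k(W)/K}\Tr_{K'/k(W)}(\sigma')=0,
$$
which contradicts \eqref{sigma}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\dim X>0$. Let $Y\to X$ be given by Theorem \ref{negative}. It is a
splinter by Lemma \ref{crepant}, so Theorem \ref{JLR}(3) provides $u:C\to Y_{\reg}$ with
$u^*\cT_Y$ ample. After composing $u$ with a high power of the $k$--linear Frobenius
morphism, we have $H^1(C,u^*\cT_Y(-P-P'))=0$ for all $P,P'\in C$. Let $M$ be an
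irreducible open neighbourhood of $u$ in $\Mor(C,Y_{\reg})$ on which these vanishings
hold. Then $M$ is smooth, and evaluation at two distinct points of $C$ is a smooth
morphism $M\to Y_{\reg}\times Y_{\reg}$, see \cite[II.1.7 and II.3.5]{Ko}. Fix
$P\in C$.

(1) Let $X^\sharp$ be proper and birational to $X$, so that there is a dominant rational
map $Y\dashrightarrow X^\sharp$. Let $k'$ be an algebraic closure of $k(Y\times Y)$, and
$(y_1,y_2)$ the generic pair of $k'$--points of $Y$. The morphism
$$
M\times C\to Y\times Y\times C,\qquad(v,P')\mapsto(v(P),v(P'),P'),
$$
is dominant. Hence there are a smooth projective curve $\Gamma$ over $k'$, a surjection
$\gamma:\Gamma\to C_{k'}$, and a rational map
$C_{k'}\times\Gamma\dashrightarrow Y_{k'}$ which sends the generic point of
$\{P\}\times\Gamma$ to $y_1$, and the generic point of the graph of $\gamma$ to $y_2$.

Compose with the map to $X^\sharp_{k'}$, and resolve the indeterminacy by blowing up
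points. The two curves just mentioned meet in $C_{k'}\times\Gamma$. The fibre of the
resolution over a point of intersection is connected, its components are rational
curves or points, and it meets both strict transforms. So the images of $y_1$ and $y_2$
in $X^\sharp_{k'}$ are joined by a chain of rational curves. They form the generic point
of $X^\sharp\times X^\sharp$, and therefore $X^\sharp$ is rationally chain connected
\cite[IV.3.2--3.6]{Ko}.

(2) Let $M_0$ be the connected component through $u$ of the smooth scheme
$\{v\in M:v(P)=u(P)\}$. Since $C$ is proper,
$\pi_1(C\times M_0)=\pi_1(C)\times\pi_1(M_0)$ by \cite[X.1.7]{SGA}. Thus evaluation at
$P$ and evaluation at a point $P'\ne P$ induce conjugate homomorphisms
$\pi_1(M_0)\to\pi_1(Y_{\reg})$. The first is trivial. The second has image of finite
index, as it comes from a dominant morphism of normal varieties. Hence
$\pi_1(Y_{\reg})$ is finite. Since $Y\to X$ is a universal homeomorphism, purity of the
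branch locus gives $\pi_1(X_{\reg})\cong\pi_1(Y_{\reg})$. For a quasi-\'etale cover of
$X$, every retraction is a constant multiple of the trace. So the degree of the cover is
nonzero in $k$.

(3) Let $\widetilde X\to Y$ be the universal quasi-\'etale cover, which is finite by
(2). It is a splinter, is crepant over $X$, and has
$\mu_{\max}(\Omega_{\widetilde X})<0$. We first show that it has no nontrivial crepant
cover. Let $\cA$ be the sheaf of algebras of a crepant cover of $\widetilde X$. It is
semistable of degree zero by Lemma \ref{crepant}. Let $\cA_s\subseteq\cA$ correspond to
the maximal separable subcover. For $e\gg0$, the $q$th power map $F^{e*}\cA\to\cA_s$ is
generically surjective, so $\deg\cA_s\ge0$. By Lemma \ref{crepant} the separable
subcover is crepant, hence quasi-\'etale, hence trivial. Now take $e$ minimal with
$\cA^q\subseteq\cO_{\widetilde X}$. If $e>0$, then $a\mapsto d(a^q)$ defines a nonzero
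map $F^{e*}\cA\to\Omega_{\widetilde X}$, which is impossible in view of the slopes.
Thus $\cA=\cO_{\widetilde X}$.

Let $X'\to X$ be any crepant cover, and let $X''$ be the normalization of $X$ in a
compositum of $k(X')$ and $k(\widetilde X)$. On $X$, the multiplication map
$\cO_{X'}\otimes\cO_{\widetilde X}\to\cO_{X''}$ is generically surjective, and its
source is semistable of degree zero. By Lemma \ref{crepant}, $X''$ is crepant over $X$,
and therefore over $\widetilde X$. So $X''=\widetilde X$, and $\widetilde X\to X$
factors through $X'$.
\end{proof}

The following removes the restrictions on the relative dimension, on the characteristic
and on the canonical divisor from the positive characteristic theorem of \cite{OPTWX}.

\begin{cor}\label{family}
Let $S$ be an excellent integral scheme of characteristic $p>0$, and let $g:X\to S$ be a
flat projective morphism with $g_*\cO_X=\cO_S$. If $X$ is a splinter, then every
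geometric fibre of $g$ is rationally chain connected.
\end{cor}

\begin{proof}
Let $k_0$ be the function field of $S$. Normal finite covers of the generic fibre
$X_{k_0}$ extend over $X$ by normalization, so $X_{k_0}$ is a splinter. For a finite
extension $k_1$ of $k_0$, the morphism $X_{k_1}\to X_{k_0}$ has trivial relative
dualizing sheaf, and $H^0(X_{k_1},\cO)=k_1$. The second paragraph of the proof of Lemma
\ref{crepant} then shows that $X_{k_1}$ is a splinter, compare \cite{KV}. Every finite
surjection onto the geometric generic fibre is defined over some $k_1$, so this fibre is
a connected splinter. It is rationally chain connected by Theorem \ref{main}. This
property specializes in proper flat families, see \cite[IV.3.5]{Ko} and
\cite[\S2.4]{OPTWX}.
\end{proof}

\begin{thebibliography}{GLPSTZ}

\bibitem[Bh]{Bh} B. Bhatt, {\it Derived splinters in positive characteristic},
Compos. Math. {\bf 148} (2012), 1757--1786.

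\bibitem[BMP+]{BMP} B. Bhatt, L. Ma, Z. Patakfalvi, K. Schwede, K. Tucker, J. Waldron
and J. Witaszek, {\it Globally $+$--regular varieties and the minimal model program for
threefolds in mixed characteristic}, Publ. Math. IH\'ES {\bf 138} (2023), 69--227.

\bibitem[BM]{BM} F. Bogomolov and M. McQuillan, {\it Rational curves on foliated
varieties}, in: Foliation theory in algebraic geometry, Springer, 2016, 21--51.

\bibitem[Bo]{Bo} J.-B. Bost, {\it Algebraic leaves of algebraic foliations over number
fields}, Publ. Math. IH\'ES {\bf 93} (2001), 161--221.

\bibitem[CST]{CST} J. Carvajal-Rojas, K. Schwede and K. Tucker, {\it Fundamental groups
of F--regular singularities via F--signature}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 51}
(2018), 993--1016.

\bibitem[Ek]{Ek} T. Ekedahl, {\it Foliations and inseparable morphisms}, Proc. Sympos.
Pure Math. {\bf 46}, Part 2 (1987), 139--149.

\bibitem[Ep]{Ep} H. Epp, {\it Eliminating wild ramification}, Invent. Math. {\bf 19}
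(1973), 235--249.

\bibitem[GLPSTZ]{GLPSTZ} Y. Gongyo, Z. Li, Z. Patakfalvi, K. Schwede, H. Tanaka and
R. Zong, {\it On rational connectedness of globally F--regular threefolds}, Adv. Math.
{\bf 280} (2015), 47--78.

\bibitem[Gr]{Gr} P. Grabowski, {\it Power towers: purely inseparable Galois theory and
foliations in positive characteristic}, arXiv:2510.06058.

\bibitem[HH]{HH} M. Hochster and C. Huneke, {\it Infinite integral extensions and big
Cohen--Macaulay algebras}, Ann. of Math. {\bf 135} (1992), 53--89.

\bibitem[JLR1]{JLR1} E. Jovinelly, B. Lehmann and E. Riedl, {\it Free curves and
fundamental groups}, arXiv:2510.27031.

\bibitem[JLR2]{JLR2} E. Jovinelly, B. Lehmann and E. Riedl, {\it Globally F--regular
varieties are rationally chain connected}, arXiv:2611.25068.

\bibitem[Ko]{Ko} J. Koll\'ar, {\it Rational curves on algebraic varieties}, Springer,
1996.

\bibitem[KV]{KV} J. Krah and C. Vial, {\it On proper splinters in positive
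characteristic}, preprint, 2023.

\bibitem[La]{La} A. Langer, {\it Semistable sheaves in positive characteristic}, Ann. of
Math. {\bf 159} (2004), 251--276.

\bibitem[LL]{LL} L. Li and G. Liu, {\it Local fundamental group schemes of
Frobenius-split varieties}, arXiv:2612.16072.

\bibitem[OPTWX]{OPTWX} E. A. \"Ozavc{\i}, Z. Patakfalvi, K. Tucker, J. Waldron and
Z. Xu, {\it On rational chain connectedness of globally $+$--regular varieties},
arXiv:2602.16945.

\bibitem[RR]{RR} S. Ramanan and A. Ramanathan, {\it Some remarks on the instability
flag}, T\^ohoku Math. J. {\bf 36} (1984), 269--291.

\bibitem[RG]{RG} M. Raynaud and L. Gruson, {\it Crit\`eres de platitude et de
projectivit\'e}, Invent. Math. {\bf 13} (1971), 1--89.

\bibitem[Se]{Se} A. Seidenberg, {\it Derivations and integral closure}, Pacific J. Math.
{\bf 16} (1966), 167--173.

\bibitem[SGA1]{SGA} A. Grothendieck, {\it Rev\^etements \'etales et groupe fondamental},
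Lecture Notes in Math. {\bf 224}, Springer, 1971.

\bibitem[Si]{Si} A. K. Singh, {\it $\mathbb Q$--Gorenstein splinter rings of
characteristic $p$ are F--regular}, Math. Proc. Cambridge Philos. Soc. {\bf 127} (1999),
201--205.

\bibitem[St]{St} The Stacks Project Authors, {\it The Stacks Project}.

\bibitem[Vi]{Vi} C. Vial, {\it Fundamental group schemes of globally F--regular
varieties}, arXiv:2607.26785.

\end{thebibliography}

\end{document}
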